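# Approximate All-Pairs Vertex Connectivity in Boolean Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the *all-pairs vertex connectivity* problem. Given an undirected graph with $n$ weighted vertices and $m$ edges, the task is to find, for every pair of vertices, the least weight of vertex failures that disconnects them. The exact problem has no Gomory–Hu tree and needs $n^{3-o(1)}$ time under SETH, even in sparse graphs. On dense graphs, one maximum flow per pair takes $n^{4+o(1)}$ time.

We determine the complexity of approximating it. For polynomially bounded weights, we compute a polylogarithmic approximation of all values using $n^{o(1)}$ Boolean products of $n\times n$ matrices, and hence in $n^{\omega+o(1)}$ time. A variant without fast matrix multiplication takes $mn^{1+o(1)}$ time. Conversely, any approximation algorithm multiplies Boolean matrices. The two problems are therefore equivalent up to sub-polynomial factors.

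## 1 Introduction

A vertex-failure connectivity oracle decides whether a *given* set of failed vertices disconnects a pair $(s,t)$. Long and Saranurak [LS22] obtained a near-optimal oracle, and introduced fast vertex expander decomposition for the purpose. We consider the worst-case form of the question: for every pair, how costly is the *cheapest* set of failures that disconnects it?

More precisely, let $G=(V,E)$ be an undirected graph with $n$ vertices, $m\ge n$ edges, and positive integer vertex weights $w(v)\le n^{O(1)}$. For distinct nonadjacent $s,t$, let $\kappa(s,t)$ be the minimum weight of a set $S\subseteq V\setminus\{s,t\}$ that separates $s$ from $t$. This is also the maximum $s$-$t$ flow under vertex capacities. An *$\alpha$-approximation* is a table $\tilde\kappa$ with $\kappa(s,t)\le\tilde\kappa(s,t)\le\alpha\,\kappa(s,t)$ for all such pairs. We use $\hat O(\cdot)$ to hide $n^{o(1)}$ factors.

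The edge version of this problem is well understood. All answers are encoded by a Gomory–Hu tree [GH61], which can be built in almost-linear time [ALPS23].

The vertex version is much harder. No cut tree exists [Ben95], and even for unit weights the answers may need $\Omega(n^2)$ bits [PSY22]. Computing them is as hard as detecting a 4-clique, so combinatorial algorithms are not expected to beat $n^{4-o(1)}$ time [HLSW23]. With weights, SETH rules out $n^{3-\epsilon}$ time even when $m=O(n)$ [AKT20]. All these barriers concern exact values, which leaves the following question.

> *How fast can all vertex connectivities be approximated?*

We answer it for polylogarithmic approximation, up to sub-polynomial factors in the running time.

**Theorem 1.1.** *There is a randomized algorithm that, with high probability, computes an $O(\log^7 n)$-approximation of all-pairs vertex connectivity. It uses $n^{o(1)}$ Boolean products of $n\times n$ matrices and $\hat O(n^2)$ additional time. In particular, it runs in $\hat O(n^\omega)$ time.*

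Here $\omega<2.372$ is the matrix multiplication exponent. A recent preprint gives $\omega\le 9/4$ [Ope26]. To our knowledge, no truly subcubic algorithm with an $n^{o(1)}$ approximation factor was previously published, even for unit weights.

Our second algorithm is faster on sparse graphs. It is *combinatorial*, meaning that it does not use fast matrix multiplication.

**Theorem 1.2.** *There is a randomized combinatorial algorithm that, with high probability, computes an $O(\log^4 n)$-approximation $\tilde\kappa$ in $\hat O(mn)$ time. Afterwards, given $(s,t)$, it returns an $s$-$t$ separator of weight at most $\tilde\kappa(s,t)$ in $O(n\log^2 n)$ time.*

When $m=n^{1+o(1)}$, this running time is almost linear in the size of the output. A simple reduction shows that both theorems are tight.

**Theorem 1.3.** *Let $\alpha\le n^{O(1)}$ and $d\le n$. The Boolean product of an $n\times d$ and a $d\times n$ matrix can be read off from an $\alpha$-approximation on a graph with $O(n)$ vertices and $O(nd)$ edges. Consequently:*

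1. *For every $\xi\ge2$, an $O(\log^7 n)$-approximation is computable in randomized $\hat O(n^\xi)$ time if and only if Boolean matrix multiplication (BMM) is.*
2. *Under the combinatorial BMM conjecture [AW14], no combinatorial algorithm computes an $\alpha$-approximation in $O((mn)^{1-\epsilon})$ time for any constant $\epsilon>0$.*

The reduction uses weights. For unit weights our upper bounds still hold, but we have no lower bound beyond the output size. We also do not obtain a constant approximation factor.

| | Weights | Answer | Time |
|---|---|---|---|
| One flow per pair [CKL+22] | general | exact | $\hat O(n^2m)$ |
| Pettie, Saranurak, Yin [PSY22] | unit | $\min\{\kappa,k\}$ | $\hat O(m\,\mathrm{poly}(k)+n^2)$ |
| Akmal, Jin [AJ23] | unit | $\min\{\kappa,k\}$ | $\hat O(k^2n^\omega)$ |
| **This paper** | general | $O(\log^4 n)$-approximate | $\hat O(mn)$ |
| **This paper** | general | $O(\log^7 n)$-approximate | $\hat O(n^\omega)$ |

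*Table 1: Algorithms for all-pairs vertex connectivity.*

**Technical Highlights.** There are two main ingredients. The first is a substitute for the Gomory–Hu tree. We give each vertex $s$ a vector $f_s$ with at most $n$ coordinates such that $\kappa(s,t)\approx\sum_\gamma\min\{f_s(\gamma),f_t(\gamma)\}$. Each vector is determined by polylogarithmically many maximum flows.

The second is a way to approximate the flows of all vertices together. We find one sparse subgraph outside of which every flow needs few steps on average. The remaining useful edges are then discovered in $n^{o(1)}$ rounds of sampling, and each round is implemented by Boolean products.

**Related work.** Vertex-failure oracles are developed in [DP20, LS22, LLP+26, BFSW26]. Global vertex connectivity of unweighted graphs is computable in almost-linear time [LNP+21].

We use several known ideas.

- Our hierarchy is a fast, weighted variant of the vertex expander hierarchies of [LS22, LPS25]. Improving a balanced separator until it is well linked follows [LPS25].
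- We certify linkedness by the cut-matching game [KRV09], discarding vertices as in [RST14].
- Making flows short is the theme of flow shortcuts [HJL+25], and enumerating terminal bipartitions comes from mimicking networks [HKNR98].
- Our sampling loop is modeled on the reweighting methods of Clarkson [Cla95] and Assadi [Ass24]. It finds witnesses as in [Sei95].

**Organization.** Section 2 gives an overview and Section 3 fixes notation. Section 4 constructs the hierarchy. Section 5 derives the formula for $\kappa$ and proves Theorem 1.2. Sections 6 and 7 prove Theorem 1.1, and Section 8 proves Theorem 1.3. Section 9 lists open problems. Appendix A analyzes the cut-matching game.

## 2 Technical Overview

### 2.1 From Pairs to Single Vertices

Suppose that $U$ is a well-linked set, so flow can be moved around inside $U$ with low congestion. Consider the $s$-$t$ paths that meet $U$. They carry at most the smaller of the maximum $s$-$U$ flow and the maximum $t$-$U$ flow. Conversely, we can nearly route this amount, by sending both flows to $U$ and joining them there. So these paths are accounted for by one number per vertex.

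Every other path lies in a connected component of $G\setminus U$, and we recurse on the components. If the sets $U$ are close to balanced separators, the recursion is shallow. The contributions of all its nodes can then be routed simultaneously with polylogarithmic congestion.

### 2.2 Many Flows in One Graph

It remains to approximate $n$ maximum flows in a common graph, without reading the graph $n$ times. For each instance, we solve the problem exactly on a sparse sample. We then sample again, favoring the edges that crossed earlier cuts.

This process ensures that no edge is violated often. Hence the cuts it finds are nearly valid against *short* paths. A long path, however, may escape through a different edge in every round.

We handle long paths using the hierarchy. Between its first and last visit to a small group of well-linked sets, a flow can be rerouted on a precomputed sparse subgraph. Only $n^{o(1)}$ edges of each path remain outside that subgraph. We include the subgraph in every sample, so $n^{o(1)}$ rounds suffice.

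## 3 Preliminaries

We write $|H|$ for the number of vertices of a graph $H$, and $N(s)$ for the set of neighbors of $s$. For a vector $x$, let $x(S)=\sum_{v\in S}x(v)$. A *vertex cut* is a partition $(L,S,R)$ of the vertices with no edge between $L$ and $R$. Its parts may be empty.

A *flow* is a collection of walks with nonnegative weights, where a single vertex counts as a walk. Its *value* is its total weight. It goes *from $x$ to $y$* if, for each $v$, weight $x(v)$ starts at $v$ and weight $y(v)$ ends at $v$. The *load* of a vertex or an edge is the weight of the walks using it, counted with multiplicity. The flow has *congestion* $c$ if every vertex $v$ has load at most $c\,w(v)$.

By joining walks at common endpoints and discarding cycles, a flow from $x+z$ to $y+z$ becomes a flow from $x$ to $y$ with no larger loads. We call this *concatenation*.

For vertex sets $A,B$, let $\lambda_H(A,B)$ be the maximum value of an $A$-$B$ flow in $H$ with congestion 1. By the max-flow min-cut theorem, it is the minimum weight of a set meeting every $A$-$B$ path. Equivalently, it is the minimum of $w(S)$ over vertex cuts with $A\cap R=B\cap L=\emptyset$.

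**Proposition 3.1.** *If $s\neq t$ are nonadjacent, then $\kappa(s,t)=\lambda_G(N(s),N(t))$.*

*Proof.* An $s$-$t$ separator meets every $N(s)$-$N(t)$ path. Conversely, removing the endpoints from the paths of a maximum $s$-$t$ flow gives an $N(s)$-$N(t)$ flow. ∎

For unit weights, one also defines $\kappa(s,t)$ for adjacent pairs, as the number of internally disjoint paths. Then $\lambda_G(N(s),N(t))$ is $\kappa(s,t)$ or $\kappa(s,t)+1$, so our estimates cover these pairs too.

**Lemma 3.2** ([CKL+22, BCK+23]). *Consider a graph with $n'\le n$ vertices and $m'$ edges, whose vertex capacities, supplies and demands are integers bounded by $n^{O(1)}$. A maximum flow and a minimum cut can be computed in $\hat O(m'+n')$ time.*

We may assume that the flow uses $O(n')$ edges. Indeed, after splitting each vertex, the uncapacitated arcs $u_{\rm out}\to v_{\rm in}$ form a bipartite graph. Using dynamic trees [ST83], we cancel alternating cycles there until the support is a forest. Such a flow decomposes into $O(n')$ paths in $O(n'^2)$ further time.

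## 4 The Linked Hierarchy

**Definition 4.1.** A set $U$ is *$\beta$-linked* in $H$ if the following holds. For all nonnegative vectors $x,y\le w$ supported on $U$ with $x(U)=y(U)$, there is a flow in $H$ from $x$ to $y$ with congestion $\beta$.

**Definition 4.2.** A *hierarchy* is a rooted forest whose nodes are connected induced subgraphs of $G$, called *components*. The roots are the connected components of $G$. Each component $\gamma$ has a nonempty set $U(\gamma)\subseteq V(\gamma)$ of *terminals*, and its children are the connected components of $\gamma\setminus U(\gamma)$.

The terminal sets partition $V$, so there are at most $n$ components. Components of equal depth are disjoint and nonadjacent. If there are $h$ levels, each vertex lies in at most $h$ components.

Set $r=\lceil\log\log n\rceil$.

**Theorem 4.3.** *In $\hat O(n^2)$ time, with high probability, we can compute a hierarchy with the following properties.*

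1. *Each $U(\gamma)$ is $\beta$-linked in a computed subgraph $H_\gamma\subseteq\gamma$ with $O(|\gamma|\log^2n)$ edges, where $\beta=O(\log^2 n)$.*
2. *Along any root-to-leaf path, the number of vertices halves every $O(r)$ steps. In particular, there are $h=O(r\log n)$ levels.*

The construction uses the next lemma, proved in Appendix A. Let $\delta=n^{-1/r}/4$, and let $T=\Theta(\log^2n)$ with a large enough constant.

**Lemma 4.4.** *Given an induced subgraph $\gamma$ and a nonempty set $X\subseteq V(\gamma)$, in $\hat O(|\gamma|^2)$ time and with high probability we can find either*

- *(a) a vertex cut $(L,S,R)$ of $\gamma$ with $w(S)\le\min\{w(X\setminus L),\,w(X\setminus R)\}-\frac{\delta}{4T}w(X)$; or*
- *(b) a set $U\subseteq X$ with $w(X\setminus U)\le\delta\,w(X)$, and a subgraph of $\gamma$ with $O(T|\gamma|)$ edges in which $U$ is $4(T+1)$-linked.*

*Proof of Theorem 4.3.* We proceed top-down. Each component $\gamma$ comes with a number $\nu$ satisfying $\nu/2<|\gamma|\le\nu$. It also comes with a *balanced* set $X$, meaning that every connected component of $\gamma\setminus X$ has at most $\nu/2$ vertices. A balanced set is nonempty. A *fresh* component has $\nu=|\gamma|$ and $X=V(\gamma)$. The roots are fresh.

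Apply Lemma 4.4 to $\gamma$ and $X$.

In case (a), assume by symmetry that $|L|\le|R|$. Replace $X$ by $(X\cap R)\cup S$ and repeat. The new set is balanced, because a remaining connected component either lies in $L$, which has at most $\nu/2$ vertices, or lies in $R$ and avoids the old $X$. The weight of $X$ is multiplied by at most $1-\delta/(4T)$. So case (a) occurs $O(T\delta^{-1}\log n)=n^{o(1)}$ times for $\gamma$.

In case (b), set $U(\gamma)=U$ and let $H_\gamma$ be the returned subgraph. This gives property 1. A child $\gamma'$ with more than $\nu/2$ vertices inherits $\nu$ and the balanced set $X\cap V(\gamma')$. All other children are fresh.

Each inheritance multiplies $w(X)$ by at most $\delta$, while $1\le w(X)\le n^{O(1)}$. Hence a downward path meets a fresh component every $O(r)$ steps. Each fresh component has at most half as many vertices as the previous fresh one, which gives property 2. The running time is $\sum_\gamma\hat O(|\gamma|^2)=\hat O(hn^2)$. ∎

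## 5 A Formula for All Pairs

Fix the hierarchy of Theorem 4.3. For a vertex $s$ and a component $\gamma$, define
$$f_s(\gamma)=\lambda_\gamma\bigl(N(s)\cap V(\gamma),\,U(\gamma)\bigr),\qquad \Sigma(s,t)=\sum_\gamma\min\{f_s(\gamma),f_t(\gamma)\}.$$

**Theorem 5.1.** *For all $s,t$,*
$$\lambda_G(N(s),N(t))\le\Sigma(s,t)\le h(\beta+2)\,\lambda_G(N(s),N(t)).$$

*Proof.* For each $\gamma$, take the lighter of the two minimum cuts defining $f_s(\gamma)$ and $f_t(\gamma)$. Let $S$ be the union of these vertex sets, so $w(S)\le\Sigma(s,t)$.

Consider any $N(s)$-$N(t)$ path, and let $\gamma$ be the deepest component containing it. The path meets $U(\gamma)$, since otherwise it would lie in a child. It therefore contains both an $N(s)$-$U(\gamma)$ path and an $N(t)$-$U(\gamma)$ path inside $\gamma$. So it meets $S$, which proves the first inequality.

For the second inequality, fix $\gamma$ and let $F=\min\{f_s(\gamma),f_t(\gamma)\}$. Inside $\gamma$, route $F$ units from $N(s)$ to $U(\gamma)$ and $F$ units from $U(\gamma)$ to $N(t)$, each with congestion 1. The end vector of the first flow and the start vector of the second are both at most $w$. Linkedness joins them with congestion $\beta$.

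Concatenation gives an $N(s)$-$N(t)$ flow in $\gamma$ of value $F$ and congestion $\beta+2$. The sum of these flows over all components has value $\Sigma(s,t)$ and congestion $h(\beta+2)$. ∎

*Proof of Theorem 1.2.* Compute every $f_s(\gamma)$ by Lemma 3.2, and store the corresponding cuts. The components have $O(hm)$ vertices and edges in total, so this takes $\hat O(m)$ time per vertex $s$.

The value $f_s(\gamma)$ is nonzero only if $s$ has a neighbor in $\gamma$, which holds for at most $h\deg(s)$ components. So all sums $\Sigma(s,t)$ take $O(hmn)$ time.

Output $\tilde\kappa=\Sigma$. By Proposition 3.1 and Theorem 5.1, the approximation factor is $O(h\beta)=O(\log^4n)$. Given $(s,t)$, we assemble the set $S$ from the proof above in $O(hn)$ time and return $S\setminus\{s,t\}$. This set meets the interior of every $s$-$t$ path. ∎

## 6 The Free Edges

This section constructs the sparse subgraph described in Section 2.2.

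**Theorem 6.1.** *There are $c=O(h\beta)$ and $\Lambda=n^{O(1/\log\log n)}$ with the following property. For any component $\gamma_0$, we can compute in $\hat O(|\gamma_0|^2)$ time a set of $\hat O(|\gamma_0|)$ edges of $\gamma_0$, called* free*. For all $A,B\subseteq V(\gamma_0)$, there is an $A$-$B$ flow in $\gamma_0$ of value $F=\lambda_{\gamma_0}(A,B)$ and congestion $c$ whose total load on non-free edges is at most $\Lambda F$.*

### 6.1 Construction

Let $K=\lceil\log^{1/3}n\rceil$. We partition the subtree rooted at $\gamma_0$ into *blocks*. The block with *top* $\gamma$ consists of $\gamma$ and all its descendants with more than $|\gamma|/K$ vertices. The first top is $\gamma_0$. Every child of a block member that lies outside the block is a new top.

A root-to-leaf path meets at most $\ell=1+\lceil\log_Kn\rceil$ blocks. By Theorem 4.3, a block spans $O(r\log K)$ levels, and it has fewer than $K$ members on each. So it has $k=O(\sqrt{\log n})$ members.

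Consider a block with top $\gamma$ and terminal sets $U_1,\dots,U_k$. For $P\subseteq[k]$, write $U_P=\bigcup_{i\in P}U_i$. For every $P$, compute a maximum flow in $\gamma$ from $U_P$ to $U_{[k]\setminus P}$ that uses $O(|\gamma|)$ edges.

The free edges are the edges of these flows, over all blocks, together with the edges of $H_\gamma$ for every $\gamma$ in the subtree. Since $2^k=n^{o(1)}$, the size and time bounds hold.

### 6.2 Rerouting

**Lemma 6.2.** *Consider a block as above. Suppose $\gamma$ has a flow of congestion 1 from $x$ to $y$, where $x$ and $y$ are supported on $U_{[k]}$. Then $\gamma$ has a flow from $x$ to $y$ that uses only free edges. Its load on $v$ is at most $(1+2\beta k_v)\,w(v)$, where $k_v$ is the number of block members containing $v$.*

*Proof.* Let $H$ be the graph on $V(\gamma)$ formed by the edges of the block's $2^k$ flows. Put $d_i=x(U_i)-y(U_i)$. For every $P$, the given flow sends at least $\sum_{i\in P}d_i$ units from $U_P$ to $U_{[k]\setminus P}$. Hence
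$$\sum_{i\in P}d_i\le\lambda_\gamma(U_P,U_{[k]\setminus P})=\lambda_H(U_P,U_{[k]\setminus P}).\tag{1}$$

For each $i$, add to $H$ an uncapacitated hub that is adjacent to $U_i$ and has net supply $d_i$. Any cut that has exactly the hubs of $P$ on its source side has capacity at least the right side of (1). By the max-flow min-cut theorem, the supplies can be routed with congestion 1.

Breaking this flow at the hubs gives a flow in $H$ from some $x'$ to some $y'$. Both vectors are supported on $U_{[k]}$ and bounded by $w$, and $x'(U_i)-y'(U_i)=d_i$.

On each $U_i$, the vectors $x+y'$ and $y+x'$ have equal sums and are at most $2w$. Route the first to the second in the linking subgraph of $U_i$, with congestion $2\beta$. Altogether we have a flow from $x+x'+y'$ to $y+x'+y'$, and concatenation finishes the proof. ∎

*Proof of Theorem 6.1.* Take a maximum $A$-$B$ flow consisting of simple paths. We cut its paths into pieces, starting at the first block.

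Suppose a subpath lies in the top $\gamma$ of a block with terminals $X=U_{[k]}$. If it meets $X$, we assign to the block its *middle*, which runs from its first to its last vertex in $X$. We *retain* the at most two edges of the subpath next to the middle. At most two subpaths remain, and they avoid $X$. If the subpath does not meet $X$, it remains whole. Each remaining subpath lies in a connected component of $\gamma\setminus X$. That component is the top of another block, and we continue there.

Every original path is thus divided into middles and fewer than $\Lambda:=2^{\ell+1}$ retained edges.

The middles assigned to one block form a flow of congestion 1. Replace it by the flow from Lemma 6.2, which has the same start and end vectors. Concatenating all replacements and all retained edges gives an $A$-$B$ flow of value $F$. Its congestion is at most $(1+2\beta)h+2$. Only retained edges can be non-free, and their total load is at most $\Lambda F$. ∎

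## 7 Computing All Flows by Boolean Products

**Theorem 7.1.** *With high probability, using $n^{o(1)}$ Boolean $n\times n$ products and $\hat O(n^2)$ additional time, we can compute integers $\tilde f_s(\gamma)$ such that $f_s(\gamma)/(2c)\le\tilde f_s(\gamma)\le f_s(\gamma)$ for all $s$ and $\gamma$.*

### 7.1 One Instance

Fix $s$ and $\gamma$. Write $A=N(s)\cap V(\gamma)$ and $F=f_s(\gamma)$. For a large constant $C$, set
$$\epsilon=\frac1{8\Lambda},\quad \rho=\lceil8\Lambda\ln n\rceil,\quad J=\Bigl\lceil\log\frac{4n}\epsilon\Bigr\rceil+1,\quad\theta=\frac\epsilon{8J},\quad\tau=\lceil C\theta^{-2}\ln n\rceil .$$
Note that $\rho$ and $\tau$ are $n^{o(1)}$.

Each vertex $v$ of $\gamma$ has two counters $a(v)$ and $b(v)$, initially zero. The *level sets* are $\{v:a(v)=j\}$ and $\{v:b(v)=j\}$ for $0\le j\le\rho$. We run $\rho$ rounds, each with three steps.

1. **Sample.** Perform $\tau$ independent *trials*. In a trial, for each $0\le i\le\lceil\log 2n\rceil$, keep every entry of the adjacency matrix of $\gamma$ independently with probability $2^{-i}$. For each vertex $u$ and level set $Q$, if row $u$ has exactly one kept entry in $Q$, sample that edge.
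2. **Solve.** In the graph of sampled and free edges, compute a minimum vertex cut $(L,S,R)$ with $A\cap R=U(\gamma)\cap L=\emptyset$.
3. **Count.** Increment $a(v)$ for $v\in L$, and increment $b(v)$ for $v\notin R$.

The output $\tilde f_s(\gamma)$ is the largest $w(S)$ seen. It is at most $F$, because Step 2 works in a subgraph of $\gamma$. The analysis below remains valid if Step 1 samples additional edges of $\gamma$.

View each edge as two opposite arcs, and give the arc $(u,v)$ the *importance* $e^{a(u)-b(v)}$. Importances appear only in the analysis. We may assume that $\gamma$ has an edge, as otherwise Step 2 is exact.

**Lemma 7.2.** *In each round, with high probability, the following holds for all disjoint sets $L,R$ simultaneously. If the arcs from $L$ to $R$ carry at least an $\epsilon$ fraction of the total importance, then some edge between $L$ and $R$ is sampled.*

*Proof.* Condition on the earlier rounds, and normalize the total importance to 1. Let $d^+(u)$ be the importance leaving $u$, and $d^-(v)$ the importance entering $v$.

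Fix such a pair $L,R$. Suppose first that its arcs $(u,v)$ with $d^+(u)\le d^-(v)$ carry at least $\epsilon/2$. Vertices with $d^+(u)<\epsilon/(4n)$ account for less than $\epsilon/4$. Divide the other vertices into at most $J$ classes of the form $d^+(u)\in[\sigma,2\sigma)$, where $\sigma\le1$ is a power of two. For some $\sigma$, the vertices of $L$ in that class send at least $\epsilon/(4J)=2\theta$ to
$$Y=\{v\in R: d^-(v)\ge\sigma\}.$$

Let $Z$ consist of those vertices $u$ of this class in $L$ that send at least $\theta\,d^+(u)$ to $Y$. The others send at most $\theta$ in total. So $Z$ sends at least $\theta$, and $|Z|\ge\theta/(2\sigma)$.

We take a union bound over such triples $(\sigma,Y,Z)$. At most $1/\sigma$ vertices have $d^+\ge\sigma$, and at most $1/\sigma$ have $d^-\ge\sigma$. Hence there are at most $4^{1/\sigma}$ choices of $(Y,Z)$ for each $\sigma$.

Fix one choice, and let $u\in Z$. The arcs from $u$ to a single level set of $b$ all have equal importance. So there is a level set $Q$ in which $u$ has $q\ge1$ neighbors, at least $\theta q$ of them in $Y$. Some sampling rate $p$ lies in $(\frac1{4q},\frac1{2q}]$. At that rate, row $u$ samples an edge to $Y$ with probability at least $\theta qp(1-p)^{q-1}\ge\theta/8$.

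Rows and trials are independent. So no edge between $Z$ and $Y$ is sampled with probability at most
$$\exp\Bigl(-\tau\cdot\frac\theta8\cdot\frac\theta{2\sigma}\Bigr)\le n^{-C/(16\sigma)}.$$
This beats the union bound.

In the remaining case, the arcs with $d^-(v)\le d^+(u)$ carry at least $\epsilon/2$. The argument is symmetric, using the rows of $R$ and the level sets of $a$. ∎

**Lemma 7.3.** *With high probability, $\tilde f_s(\gamma)\ge F/(2c)$.*

*Proof.* Let $(L_j,S_j,R_j)$ be the cut of round $j$. In that round, $a(u)-b(v)$ changes by
$$g_j(u,v)=\mathbf 1[u\in L_j]-\mathbf 1[v\notin R_j].$$
This equals 1 if $u\in L_j$ and $v\in R_j$, and is at most 0 otherwise. In particular, it is at most 0 on free edges.

No sampled edge joins $L_j$ and $R_j$. By Lemma 7.2, the total importance grows by a factor of at most $1+(e-1)\epsilon\le e^{2\epsilon}$ per round. It starts below $n^2$. Therefore every arc satisfies
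$$\sum_jg_j(u,v)\le2\ln n+2\epsilon\rho\le\frac\rho{2\Lambda}.\tag{2}$$

An $A$-$U(\gamma)$ walk starts outside $R_j$ and ends outside $L_j$. So the sum of $g_j$ along the walk telescopes to 1 minus its number of visits to $S_j$.

Sum this identity over all rounds and over the weighted walks of the flow from Theorem 6.1, taken with $\gamma_0=\gamma$ and $B=U(\gamma)$. By the congestion bound and (2),
$$\rho F-c\sum_jw(S_j)\le\Lambda F\cdot\frac\rho{2\Lambda}.$$
Hence some round has $w(S_j)\ge F/(2c)$. ∎

### 7.2 All Instances Together

*Proof of Theorem 7.1.* The accuracy follows from Lemma 7.3 and a union bound. Computing the free edges of all components takes $\hat O(n^2)$ time.

The graph in Step 2 has $\hat O(|\gamma|)$ edges. So Steps 2 and 3 take $\sum_{s,\gamma}\hat O(|\gamma|)=\hat O(n^2)$ time in total.

For Step 1, we treat all vertices $s$ and all components of one depth together, round by round. They share the randomly thinned adjacency matrix $M$ of the union of these components. Sharing does not affect the analysis of any single instance, because every round uses fresh randomness.

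Fix a counter, a value $j$, and a bit position. Form the Boolean matrix $M'$ whose column $s$ marks the vertices $v$ that satisfy two conditions: the counter of $v$ has value $j$ in the instance of $s$, and the index of $v$ has a 1 in that position.

Over all bit positions, the $(u,s)$ entries of the products $MM'$ spell the bitwise OR of the indices of the kept neighbors of $u$ in that level set. If this is the index of a neighbor of $u$ in its component, we sample the edge. In particular, we recover the kept neighbor whenever it is unique.

The number of products is $O(h\rho^2\tau\log^2n)=n^{o(1)}$. ∎

*Proof of Theorem 1.1.* For $j\ge0$, let $N_j(s,t)$ count the components $\gamma$ with $\tilde f_s(\gamma)\ge2^j$ and $\tilde f_t(\gamma)\ge2^j$. Only $O(\log n)$ values of $j$ matter. The sum $\sum_j2^jN_j(s,t)$ is within a factor 2 of $\sum_\gamma\min\{\tilde f_s(\gamma),\tilde f_t(\gamma)\}$.

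To estimate $N_j$, keep each component with probability $2^{-i}$, for $0\le i\le\log n$. One Boolean product tells us, for all pairs, whether a counted component was kept. This has probability above $0.6$ if $2^i\le N_j(s,t)$, and at most $1/4$ if $2^i\ge4N_j(s,t)$.

Repeat $O(\log n)$ times for each $i$. Take the largest $2^i$ for which most answers are positive, or 0 if there is none. With high probability, this estimates every $N_j(s,t)$ within a factor 4.

By Theorem 7.1, we now know every $\Sigma(s,t)$ within a factor $O(c)$. By Proposition 3.1 and Theorem 5.1, rescaling gives an approximation of $\kappa$ with factor $O(ch\beta)=O(\log^6n\,(\log\log n)^2)$. ∎

## 8 Conditional Lower Bounds

The reduction uses the usual three-layer graph of a matrix product.

*Proof of Theorem 1.3.* Let $M$ and $M'$ be the two matrices. Create vertices $x_1,\dots,x_n$ and $z_1,\dots,z_n$ of weight 1, and vertices $y_1,\dots,y_d$ of weight $\lceil2n\alpha\rceil$. Join $x_i$ to $y_k$ when $M_{ik}=1$, and join $y_k$ to $z_j$ when $M'_{kj}=1$.

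If $(MM')_{ij}=1$, then $x_i$ and $z_j$ have a heavy common neighbor, so $\tilde\kappa(x_i,z_j)\ge2n\alpha$. Otherwise, deleting the other $2n-2$ light vertices separates them, so $\tilde\kappa(x_i,z_j)<2n\alpha$.

Item 1 follows from the case $d=n$ and Theorem 1.1.

For item 2, recall that the conjecture excludes combinatorial BMM in $O(n^{3-\epsilon})$ time. A square product splits into $O(n/d)$ products of the above shape. The assumed algorithm would compute them all in $O\bigl(\frac nd(n^2d)^{1-\epsilon}\bigr)=O(n^{3-2\epsilon})$ time. ∎

## 9 Open Problems

1. Is a constant approximation possible in $\hat O(n^\omega)$ time? Our formula loses both the depth of the hierarchy and the linking congestion.
2. For unit weights, is a polylogarithmic approximation possible in $\hat O(n^2)$ time on dense graphs?
3. Does Theorem 1.1 extend to directed graphs? The construction of the linked hierarchy relies on edges being undirected.

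## A Omitted Proof

*Proof of Lemma 4.4.* We maintain an active set $Y\subseteq X$, and a probability vector $p_v\in\mathbb R^X$ for each $v\in X$. Initially $Y=X$ and $p_v$ is the unit vector at $v$. Let $\mu$ be the $w$-weighted mean of the vectors $p_v$ over $v\in Y$, and define
$$\Phi=\sum_{v\in Y}w(v)\|p_v-\mu\|^2.$$
Initially $\Phi\le w(X)$.

**One round.** We play up to $T$ rounds. Draw a uniformly random $g\in\{\pm1\}^X$ and put $\pi_v=\langle p_v-\mu,g\rangle$. Let $\eta$ be a weighted median of these values on $Y$.

Split the weights on $Y$ as $w=x+y$, with $x(Y)=y(Y)=w(Y)/2$. Here $x$ is supported where $\pi_v\le\eta$, and $y$ is supported where $\pi_v\ge\eta$. Both vectors can be taken half-integral.

Compute a maximum flow in $\gamma$ with congestion 1, supplies $x$ and demands $y$. Let its value be $w(Y)/2-\Delta$. A minimum cut yields a vertex cut with
$$x(R)+w(S)+y(L)\le w(Y)/2-\Delta.$$
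Thus $w(S)\le w(X\setminus R)-\Delta$ and $w(S)\le w(X\setminus L)-\Delta$. If $\Delta>\delta\,w(X)/(4T)$, we return this cut as outcome (a).

Otherwise, let $M(u,v)$ be the amount sent from $u$ to $v$. Put $\bar M(u,v)=M(u,v)+M(v,u)$ and $m(v)=\sum_u\bar M(u,v)$, so $m(v)\le w(v)$. For $v\in Y$, replace $p_v$ by the vector $p'_v$ defined by
$$w(v)\,p'_v=(w(v)-m(v))\,p_v+\sum_u\bar M(u,v)\,\frac{p_u+p_v}2 .$$

Then remove $D=\{v\in Y:m(v)<w(v)/2\}$ from $Y$, leaving $Y'$. Since $\sum_{v\in Y}(w(v)-m(v))=2\Delta$, we have $w(D)\le4\Delta$. All rounds together therefore remove weight at most $\delta\,w(X)$. In particular, $w(D)\le w(Y')$.

The flow has $O(|\gamma|)$ edges and paths, so a round takes $\hat O(|\gamma|^2)$ time. The vectors are used only to sort the values $\pi_v$, for which $O(\log n)$ bits of precision suffice.

**The potential drops.** Moving $\mu$ to the new mean can only decrease the potential. By convexity and the parallelogram law,
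$$\Phi-\Phi'\ge\frac12\sum_{u,v}M(u,v)\|p_u-p_v\|^2+\frac12\sum_{v\in D}w(v)\|p_v-\mu\|^2 .$$

By Hoeffding's inequality, with high probability every vector $z$ on the right satisfies $\langle z,g\rangle^2\le O(\log n)\|z\|^2$. If $M(u,v)>0$, then $(\pi_u-\pi_v)^2\ge(\pi_u-\eta)^2+(\pi_v-\eta)^2$. Also, $m(v)\ge w(v)/2$ on $Y'$. Hence
$$O(\log n)\,(\Phi-\Phi')\ge\sum_{v\in Y'}w(v)(\pi_v-\eta)^2+2\sum_{v\in D}w(v)\pi_v^2.\tag{3}$$

Let $\bar\pi$ be the weighted mean of $\pi$ on $Y'$. The weighted mean on $Y$ is zero, and $w(D)\le w(Y')$. So Cauchy–Schwarz gives $w(Y')\,\bar\pi^2\le\sum_{v\in D}w(v)\pi_v^2$. Moreover,
$$\sum_{v\in Y'}w(v)\pi_v^2\le\sum_{v\in Y'}w(v)(\pi_v-\eta)^2+w(Y')\,\bar\pi^2 .$$
The right side of (3) is therefore at least $Z=\sum_{v\in Y}w(v)\pi_v^2$.

We have $\mathbb EZ=\Phi$ and $\mathbb EZ^2\le3\Phi^2$. By the Paley–Zygmund inequality, $Z\ge\Phi/2$ with probability at least $1/12$. So $\Phi$ never increases, and in each round it shrinks by a factor $1-\Omega(1/\log n)$ with constant probability. After $T$ rounds, $\Phi\le1/(4n^2)$ with high probability.

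**The active set is linked.** We claim that after $j$ rounds, the edges used so far support a flow of congestion $j+1$ that sends $w(v)\,p_v(z)$ units from $v$ to $z$, for all $v,z\in X$ simultaneously.

This is clear for $j=0$. For the inductive step, first send $\bar M(u,v)/2$ units from each $v$ to each $u$. This uses every path of the new flow with half its weight in each direction, and so has congestion 1. Each vertex $u$ again holds $w(u)$ units, which then follow the previous flow according to $p_u$. The result is exactly the distribution $p'_v$, proving the claim.

Let $U$ be the final active set, and put $q(z)=\min_{v\in U}p_v(z)$. Since $\Phi\le1/(4n^2)$ and all weights are at least 1, we have $q(z)\ge\mu(z)-1/(2n)$. Thus $q(X)\ge1/2$, and the probability vector $\bar q=q/q(X)$ satisfies $\bar q\le2p_v$ for all $v\in U$.

By the claim, any nonnegative $x\le w$ supported on $U$ can be routed to $x(U)\,\bar q$ with congestion $2(T+1)$. The same holds for any such $y$ with $y(U)=x(U)$. Reversing the second flow and concatenating shows that $U$ is $4(T+1)$-linked in the union of the $T$ flows. This is outcome (b). ∎
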